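# Smoothing lci Fano and Calabi–Yau schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex projective local complete intersection, possibly reducible or non-reduced. If $X$ is Fano and $T^1_X$ is globally generated, we prove that $X$ is unobstructed and deforms to a scheme that is smooth in codimension three. In particular, every such Fano threefold is smoothable. If $\omega_X$ is trivial and $T^1_X$ is ample, we prove a Bogomolov–Tian–Todorov theorem. A related smoothing theorem shows that every polarized K3 surface with isolated lci singularities is smoothable. The main tools are new vanishing and degeneration theorems for the cotangent complex, in which positivity of $T^1_X$ replaces all restrictions on the lci singularities.

## 1. Introduction

Unless stated otherwise, $X$ is a projective lci scheme of pure dimension $n$ over $\mathbb C$. Its cotangent complex is $\mathbb L_X$, and $T^1_X=\mathcal Ext^1(\mathbb L_X,\mathcal O_X)$.

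We call $T^1_X$ *nef* or *ample* if $\mathcal O(1)$ is so on $\mathbb P(T^1_X)=\operatorname{Proj}\operatorname{Sym}T^1_X$. If $T^1_X$ is globally generated, it is nef. If the singularities are isolated, it is both ample and globally generated.

When a polarized scheme $(X,L)$ is unobstructed, its embedding by a high power of $L$ lies on a unique component of the Hilbert scheme. The *general deformation* of $(X,L)$ is a general member of that component.

### Previous results

Fantechi and Miró-Roig [FM], extending Tziolas [T1] and Nobile [No], prove that $X$ is smoothable if $T^1_X$ is globally generated and
$$H^2(X,T_X)=H^1(X,T^1_X)=0,\tag{1}$$
provided that $\omega_X^{\pm1}$ is ample or $H^2(\mathcal O_X)=0$. Condition (1) assumes that the global obstruction groups vanish. The general results for Fano and Calabi–Yau varieties that avoid it are mainly of two kinds.

* **Isolated log canonical singularities.** Threefolds were treated by Namikawa, Steenbrink and Gross [N1, N2, NS, G1], and higher dimensions by Friedman and Laza [FL]. For isolated Du Bois lci singularities and $n\ge3$, Friedman [F2] proves that Calabi–Yau varieties are unobstructed. In the same setting, Tenie [Te] deforms Fano varieties to ones with 1-rational singularities, and Calabi–Yau varieties to ones with 1-Du Bois singularities. Imagi [Im] extends this to isolated non-lci singularities.
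* **Normal and toroidal crossings.** See [F1, KN, FFR]. Tziolas [T2] smooths normal crossing Fano varieties with globally generated $T^1_X$ when $H^1(T^1_X)=0$ or there are only double points. The theorem of Felten, Filip and Ruddat [FFR] assumes an effective anticanonical class.

Fano lci varieties are also known to be unobstructed when the singularities are isolated [Te] or 1-Du Bois [FL].

### New results

**Theorem A.** *Suppose $\omega_X^{-1}$ is ample.*

1. *If $T^1_X$ is nef, then $\operatorname{Ext}^i(\mathbb L_X,\mathcal O_X)=0$ for $i\ge2$ and $H^i(\mathcal O_X)=0$ for $i\geq 1$. In particular, $X$ is unobstructed.*
2. *If $T^1_X$ is globally generated, the general deformation of $X$ has 1-rational singularities, so its singular locus has codimension at least four. In particular, $X$ is smoothable if $n\le3$.*

**Theorem B.** *Suppose $\omega_X\cong\mathcal O_X$ and $T^1_X$ is ample.*

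1. *$X$ is unobstructed.*
2. *Suppose also that $T^1_X$ is globally generated and that*
$$H^2(\mathcal O_X)=0,\quad\text{or}\quad n=2,\quad\text{or the singularities are isolated.}\tag{$*$}$$
*Then, for every ample $L$, the pair $(X,L)$ is unobstructed and its general deformation has 1-Du Bois singularities. This deformation is smooth if $n\le2$, and has at most ordinary double points if $n=3$.*

In particular, **every polarized K3 surface with isolated lci singularities has a polarized smoothing**. For these surfaces, none of the conditions in [FM, §4.2] is needed.

**Theorem C.** *Let $X$ be as in Theorem A(2) or B(2). Suppose that $X$ has hypersurface singularities, is Du Bois outside a subset of dimension at most one, and has no 1-Du Bois singular point. Then its general deformation is smooth.*

The last condition holds whenever every component of $\operatorname{Sing}X$ has codimension at most two. For example, every normal crossing Fano variety with globally generated $T^1_X$ is smoothable, in any dimension.

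These results rest on the following theorem. Exterior powers are derived, so $q$ may be negative.

**Theorem D.**

1. *If $T^1_X$ is nef and $L$ is ample, then $H^q(X,\wedge^p\mathbb L_X\otimes L^{-1})=0$ for $p+q<n$.*
2. *If $T^1_X$ is ample, then $\sum_{p+q=m}\dim H^q(X,\wedge^p\mathbb L_X)=b_m(X)$ for $m<n$.*

For general lci varieties, the vanishing in part 1 was known for $p+q<\operatorname{codim}\operatorname{Sing}X$ [BBLSZ].

Smoothability cannot be asserted in all dimensions. Section 9 gives a non-smoothable Fano fivefold with one node, and non-smoothable nodal Calabi–Yau threefolds exist [N1]. Without a hypothesis on $T^1_X$, Theorem B(1) is false [G2]. We do not settle smoothability for Fano fourfolds. Nor do we treat Calabi–Yau schemes with non-ample $T^1_X$, such as most of those in [KN].

### Method

We realize $\operatorname{Spec}\operatorname{Sym}T^1_X$ as the critical locus of a function on a smooth variety. The Koszul complex of this function encodes all the $\wedge^p\mathbb L_X$. Saito's microlocal $V$-filtration [S3] breaks it into graded de Rham complexes of vanishing cycles, which yields Theorem D.

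For smoothing, we follow the strategy of [NS] and show that a general deformation with bad singularities could be deformed further. The new difficulty is that global generation of $T^1$ need not be an open condition. Section 7 proves a substitute, using torsion-freeness of direct images in the style of Kollár.

## 2. Hodge modules

We use Saito's algebraic mixed Hodge modules [S1, S2], with filtered right $\mathcal D$-modules. By a *Hodge module* we mean a mixed Hodge module, or an eigenspace of a finite-order automorphism of one. The facts below pass to eigenspaces by functoriality. Write
$$G_p(M)=\operatorname{gr}^F_p\operatorname{DR}(M)=[\cdots\to \operatorname{gr}^F_{p-1}M\otimes T\to\operatorname{gr}^F_pM],$$
a complex in degrees $\le0$.

**(H1)** $G_p(M)$ is a complex of coherent sheaves on the reduced support of $M$. The functor $G_p$ extends to the derived category and commutes with projective direct images. If $F_{p-1}M=0$ and $g$ is projective on the support of $M$, then
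$$F_{p-1}\mathcal H^ig_*M=0,\qquad F_p\mathcal H^ig_*M=R^ig_*F_pM.$$
See [S1, 2.3.7, 3.2.6] and [S2, 2.14].

**(H2)** On a projective variety with an ample line bundle $L$, we have $H^i(G_p(M)\otimes L)=0$ for $i>0$ [S2, 2.33].

**(H3)** Let $u=0$ be a smooth divisor. Index the $V$-filtration along it decreasingly, so that the right action of $u\partial_u+\beta$ on $\operatorname{gr}_V^\beta$ is nilpotent. Then $u:F_pV^\beta\to F_pV^{\beta+1}$ is bijective for $\beta>0$. For $0\le\beta\le1$, the modules $\operatorname{gr}_V^\beta M$ with their induced filtrations are Hodge modules. If $F_{p-1}M=0$, then $F_pM\subset V^0M$. See [S1, §3.2] and [S2, §2].

**(H4)** Let $\iota$ be the inclusion of the complement of a smooth divisor. Then $\iota_*$ and $\iota_!$ are exact. If $F_{p-1}M=0$, both extensions of $M$ have $F_{p-1}=0$, and
$$F_p\iota_*M=V^0\cap\iota_*F_pM,\qquad F_p\iota_!M=V^{>0}\cap\iota_*F_pM.$$
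Here we identify $V^{>0}\iota_!M=V^{>0}\iota_*M$. See [S1, 3.2.2–3] and [S2, §2].

**Lemma 2.1.** *If $F_{p-1}M=0$, then $F_pM$ is killed by every function $g$ vanishing on $\operatorname{Supp}F_pM$.*

*Proof.* After the graph embedding, $g$ is a coordinate. By (H3), $gF_pM\subset V^1$, and $g$ is injective on $V^1$. A power of $g$ kills $F_pM$, so $gF_pM=0$. ∎

## 3. Global charts

A *chart* for $X$ is a triple $(P,E,z)$, where $P$ is smooth and quasi-projective, $E$ is a vector bundle of rank $r\geq1$, and $z$ is a regular section of $E$ with zero scheme $X$.

**Proposition 3.1.** *Let $S$ be a smooth affine variety, $\mathcal X\to S$ a flat projective family of lci schemes of pure dimension $n$, and $L$ a line bundle on $\mathcal X$. Then $\mathcal X$ has a chart with $P$ smooth over $S$, such that $L$ extends to $P$.*

*Proof.* Writing $L$ as a difference of very ample bundles, embed $\mathcal X$ in $\Pi=\mathbb P^a\times\mathbb P^b\times S$ so that $L$ extends. Let $N$ be the normal bundle. Choose $H$ very ample on $\Pi$ such that $N\otimes H$ is generated by sections $\nu_1,\dots,\nu_r$ and $H^1(N\otimes H^k)=0$ for all $k\ge1$.

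Put $Q=\operatorname{Spec}_\Pi\operatorname{Sym}(H^{\oplus r})$. The pullback $E$ of $(H^{-1})^{\oplus r}$ has a tautological section $z=(z_1,\dots,z_r)$ with zero scheme $\Pi$. Locally we trivialize $H$ and regard the $z_j$ as functions.

Let $\Lambda=\Gamma(Q,\mathcal O_Q)$, a finitely generated graded algebra, and let $\mathfrak m=\Lambda_{>0}$. Since $H$ is globally generated, $Q\to\operatorname{Spec}\Lambda$ is projective and $\mathfrak m\mathcal O_Q=(z)$. Let $Q_k\subset Q$ be defined by $(z)^{k+1}$.

*Formal construction.* We construct compatible closed subschemes $P_k\subset Q_k$, locally flat over $\mathbb C[z]/(z)^{k+1}$, with $P_0=\mathcal X$. If $(f_i)$ is a regular sequence defining $\mathcal X$ locally, let $P_1$ have equations
$$f_i+\sum_jz_j\nu_j(f_i).\tag{2}$$
Flat extensions of $P_{k-1}$ exist locally, by lifting the equations. They form a torsor under $N\otimes\operatorname{Sym}^k(H^{\oplus r})$. This sheaf has no $H^1$, so $P_k$ exists.

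*Algebraization.* Grothendieck's existence theorem gives $\widehat P\subset Q_{\widehat\Lambda}$ over the $\mathfrak m$-adic completion. Choose an exact sequence
$$\mathcal E_2\to\mathcal E_1\to\mathcal O\to\mathcal O_{\widehat P}\to0,$$
with the $\mathcal E_i$ sums of powers of $H$. By flatness, it stays exact on restriction to $\Pi$.

The functor of complexes $\mathcal E_2\to\mathcal E_1\to\mathcal O$ on $Q_{\Lambda'}$ commutes with filtered colimits of $\Lambda$-algebras $\Lambda'$. Apply Artin approximation for henselian pairs [St, Tag 0AH5]. We obtain an étale $\Lambda$-algebra $\Lambda'$ with $\Lambda'/\mathfrak m\Lambda'=\Lambda/\mathfrak m$, and a complex on $Q_{\Lambda'}$ agreeing with ours modulo $\mathfrak m^2$. Let $P$ be defined by the image $I$ of $\mathcal E_1\to\mathcal O$.

The zero scheme of $z$ on $P$ is $\mathcal X$. Exactness on $\Pi$ shows that $I/(z)I\to\mathcal O_\Pi$ is injective. By the local flatness criterion, $z$ is regular on $P$ along $\mathcal X$. Thus $P$ has dimension $\dim\mathcal X+r$ there.

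Locally, $I$ contains elements congruent to (2) modulo $(z)^2$. Their differentials in the $z$-directions are independent, because the $\nu_j$ generate $N\otimes H$. They define a smooth $S$-scheme that contains $P$ and has the same dimension, so it equals $P$ locally. Replace $P$ by a suitable neighbourhood of $\mathcal X$. ∎

## 4. A filtered Koszul complex

Fix a chart $(P,E,z)$. In this section $X$ need not be projective. Let
$$\pi:W=\operatorname{Spec}_P\operatorname{Sym}E\to P,\qquad A=(\omega_P\otimes\det E)^{-1}.$$
We use the same letter for a line bundle and its pullbacks. Thus $A|_X=\omega_X^{-1}$, and $A=\omega_W^{-1}$ on $W$.

The section $z$ defines a fibrewise linear function $w=\sum y_iz_i$ on $W$, as in [Mu, CDMO]. Its Jacobian ideal $J$ contains $w$. Since $T^1_X=\operatorname{coker}(dz:T_P|_X\to E|_X)$, the ideal $J$ defines
$$C=\operatorname{Spec}_X\operatorname{Sym}T^1_X.$$

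Let
$$\mathcal K=[\cdots\to\wedge^2T_W\to T_W\to\mathcal O_W]$$
be the Koszul complex of $dw$, in degrees $\le0$. Locally it is the tensor product of the Koszul complex of the regular sequence $z$ with that of the derivatives of $w$ along $P$. Hence the natural map
$$\pi_*\mathcal K\to(\wedge^\bullet T_P\otimes\operatorname{Sym}E)|_X$$
is a quasi-isomorphism. Give $T_P$ and $E$ weight one. As $\mathbb L_X=[E^\vee|_X\to\Omega_P|_X]$, decomposing by weight gives
$$\pi_*\mathcal K\simeq\bigoplus_{k\ge0}\big(\wedge^k\mathbb L_X[-k]\big)^\vee.\tag{3}$$
In particular, the weight-one part of $H^0(W,\mathcal K)\to H^0(C,\mathcal O_C)$ is the natural map $\operatorname{Ext}^1(\mathbb L_X,\mathcal O_X)\to H^0(T^1_X)$.

### The filtration

Let $B=\bigoplus_{p\ge0}\mathcal O_W\partial_t^p\delta$ be the left $\mathcal D$-module of the graph of $w$. For a function $h$ and a vector field $v$,
$$t(h\partial_t^p\delta)=wh\partial_t^p\delta-ph\partial_t^{p-1}\delta,\qquad v(h\partial_t^p\delta)=v(h)\partial_t^p\delta-v(w)h\partial_t^{p+1}\delta.\tag{4}$$
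Let $F$ be the filtration by order in $\partial_t$, and $V$ the $V$-filtration along $t=0$. Then $\partial_tt-\alpha$ is nilpotent on $\operatorname{gr}_V^\alpha B$, and $\delta\in V^{>0}B$.

The Hodge modules
$$\Phi_\alpha=\omega_W\otimes\operatorname{gr}_V^\alpha B,\qquad 0\le\alpha<1,$$
are, up to Tate twists, the monodromy eigenspaces of the perverse sheaf of vanishing cycles $\phi$ of $w$. They are supported on $C$.

Define ideals $I_{p,\alpha}=\operatorname{gr}_p^FV^\alpha B\subset\mathcal O_W$. Put $\mathcal I^{p+\alpha}=I_{p,\alpha}$ for $p\geq0$ and $0\le\alpha<1$, and put $\mathcal I^\gamma=\mathcal O_W$ for $\gamma<0$. This is Saito's microlocal $V$-filtration. The ideals are homogeneous, since rescaling $w$ does not change them.

**Lemma 4.1.** *The ideals $\mathcal I^\gamma$ decrease, $\mathcal I^0=\mathcal O_W$, and $J\mathcal I^\gamma\subset\mathcal I^{\gamma+1}$. Define subcomplexes and their graded pieces by*
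$$\mathcal K^\gamma=[\cdots\to\mathcal I^{\gamma-1}T_W\to\mathcal I^\gamma],\qquad\mathcal G^\gamma=\mathcal K^\gamma/\mathcal K^{>\gamma}.$$
*Then $\mathcal K^0=\mathcal K$, the complex $\mathcal K^m$ is acyclic for large integers $m$, and*
$$\mathcal G^{p+\alpha}\cong G_p(\Phi_\alpha)\otimes A.\tag{5}$$

*Proof.* We first show $I_{p+1,0}=I_{p,1}$. One inclusion follows from $\partial_tV^1\subset V^0$. Conversely, write an element of $F_{p+1}V^0B$ as $\partial_tm+h\delta$. Then $\partial_tm\in V^0$. Since $\partial_t$ is injective on $\operatorname{gr}_V^\beta$ for $\beta<1$, we get $m\in V^1$.

It follows that the ideals decrease. Formula (4) gives $J\mathcal I^\gamma\subset\mathcal I^{\gamma+1}$. It also gives (5), since $\mathcal I^{p+\alpha}/\mathcal I^{>p+\alpha}=\operatorname{gr}^F_p\operatorname{gr}^\alpha_VB$.

By (H3), $F$ is a good filtration on the $\mathcal D_W$-module $V^1B/V^2B$, and $F_pV^2B=tF_pV^1B$. Thus, for large $p$,
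$$F_{p+1}V^1B=F_1\mathcal D_W\cdot F_pV^1B+tF_{p+1}V^1B.$$
Taking leading coefficients gives $\mathcal I^{p+2}=J\mathcal I^{p+1}+w\mathcal I^{p+2}$. Hence $\mathcal I^{p+2}=J\mathcal I^{p+1}$: use Nakayama's lemma along $w=0$, and note that all these ideals are trivial elsewhere.

So $\bigoplus_{m\ge0}\mathcal I^m$ is a finitely generated graded $\operatorname{Sym}T_W$-module. Its Koszul complex is therefore exact in large degree $m$, where it equals $\mathcal K^m$. ∎

We also need dimensional reduction ([Da, Theorem A.1], [Ki]). If $i$ is the zero section of $W$, then
$$i^!\phi\cong\pi_!\phi\cong\mathbb Q_X[n].\tag{6}$$
For projective $X$, self-duality of $\phi$ then gives
$$\dim H^j(C,\phi)=b_{n-j}(X).\tag{7}$$

### Minimal exponents

The minimal exponent of $w$ at $\xi\in W$ is $\widetilde\alpha_\xi=\sup\{\gamma:\mathcal I^\gamma_\xi=\mathcal O_{W,\xi}\}$. It is finite exactly on $C$. Let $U$ be the complement of the zero section, and set
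$$\gamma_0=\min_{\xi\in U}\widetilde\alpha_\xi,\qquad e(X)=\gamma_0-r.$$
We use the following known facts.

**(E1)** The number $e(X)$ depends only on $X$. The scheme $X$ is $k$-Du Bois if and only if $e(X)\ge k$, and $k$-rational if and only if $e(X)>k$ [CDMO, CDM, MP]. The reader may take these as definitions.

**(E2)** The singular locus has codimension at least three if $e(X)\ge1$, and at least four if $e(X)>1$ [MP, CDM]. A 1-Du Bois lci threefold has only ordinary double points ([NS, Theorem 2.2], [Te, §1.3]).

**(E3)** The minimum of $\widetilde\alpha_\xi$ over all of $W$ is $\min(\gamma_0,r)$ [Mu, CDMO].

**(E4)** In a family, the local minimal exponents of the fibres take finitely many values and are lower semicontinuous. Over a dense open subset of the base, they agree with those of the total space [CDMO, Theorem 1.2].

## 5. Vanishing, degeneration and unobstructedness

Now $X$ is projective again.

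**Lemma 5.1.** *Let $M$ be a Hodge module on $C$, and let $j>0$.*

1. *If $T^1_X$ is nef and $L$ is ample on $X$, then $H^j(C,G_p(M)\otimes L)=0$.*
2. *If $T^1_X$ is ample, then $\sum_p\dim H^j(C,G_p(M))=\dim H^j(C,M)$, where the right side is the cohomology of the underlying perverse sheaf.*

*Proof.* Put $\overline C=\mathbb P(T^1_X\oplus\mathcal O_X)$. Its boundary $\overline C\setminus C=\mathbb P(T^1_X)$ is the zero locus of a section $\tau$ of $\mathcal O(1)$.

(1) The bundle $\mathcal O(1)$ is nef on $\overline C$: on a curve in the boundary this is the hypothesis, and on any other curve $\tau$ is a nonzero section. Also $\mathcal O(1)\otimes L^m$ is ample for large $m$. Hence $\mathcal O(k)\otimes L$ is ample for every $k\ge1$.

Extend $M$ to a Hodge module $\overline M$ on $\overline C$. By (H2),
$$H^j(C,G_p(M)\otimes L)=\varinjlim_kH^j(\overline C,G_p(\overline M)\otimes \mathcal O(k)\otimes L)=0.$$

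(2) For large $m$, choose $f_1,\dots,f_a\in H^0(\operatorname{Sym}^mT^1_X)$ with no common zero on $\mathbb P(T^1_X)$. Together with $\tau^m$ they define a morphism $\overline C\to\mathbb P^a$. It restricts to a projective morphism
$$f:C\to\mathbb A^a.\tag{8}$$
By ampleness, $f$ is finite away from the origin. So $\tau_{>0}f_*M$ is a complex of mixed Hodge structures supported at the origin, and the asserted equality holds for it.

The complex $\tau_{\le0}f_*M$ contributes to neither side in positive degrees. On the left this is because $\mathbb A^a$ is affine and $G_p$ lies in degrees $\le0$. On the right it is Artin vanishing. Now apply (H1). ∎

**Proof of Theorem D.** Choose a chart to which $L$ extends. By (3) and Serre duality,
$$H^j(W,\mathcal K\otimes\omega_W\otimes L)\cong\bigoplus_{p+q=n-j}H^q(X,\wedge^p\mathbb L_X\otimes L^{-1})^\vee.\tag{9}$$
By Lemma 4.1, the complex $\mathcal K\otimes\omega_W$ has, modulo an acyclic subcomplex, a finite filtration with graded pieces $G_p(\Phi_\alpha)$. Lemma 5.1(1) proves part 1.

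For part 2, use (9) with $L$ trivial. For $j>0$, Lemma 5.1(2) and (7) give
$$\sum_{p+q=n-j}\dim H^q(\wedge^p\mathbb L_X)\le\sum_\gamma\dim H^j(W,\mathcal G^\gamma\otimes\omega_W)=b_{n-j}(X).\tag{10}$$
The Hodge-completed derived de Rham complex of $X$ has graded pieces $\wedge^p\mathbb L_X[-p]$ and computes $H^*(X,\mathbb C)$ [Bh, Ha]. This gives the opposite inequality. ∎

From now on we consider two cases.

* **(F)** $\omega_X^{-1}$ is ample and $T^1_X$ is nef.
* **(CY)** $\omega_X$ is trivial and $T^1_X$ is ample.

**Corollary 5.2.** *In either case, $H^0(W,\mathcal K^\gamma)\to H^0(W,\mathcal K^\gamma/\mathcal K^{\gamma'})$ is surjective for all $\gamma\le\gamma'$.*

*Proof.* In case (F), Lemmas 4.1 and 5.1(1) give $H^1(\mathcal K^{\gamma'})=0$.

In case (CY), $\omega_W$ is trivial over $X$. Equality in (10) therefore gives
$$\dim H^1(\mathcal K)=\sum_\gamma\dim H^1(\mathcal G^\gamma)<\infty.$$
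This forces every map $H^1(\mathcal K^{>\gamma})\to H^1(\mathcal K^\gamma)$ to be injective, which implies the claim. ∎

**Proof of Theorem A(1).** Apply Theorem D(1) with $L=\omega_X^{-1}$ and $p=0,1$, and use Serre duality. ∎

**Proof of Theorem B(1).** We use Deligne's length argument. Let $X_R$ be a deformation over a local Artin $\mathbb C$-algebra $R$. Represent $\mathbf R\Gamma(X_R,\wedge^p\mathbb L_{X_R/R})$ by a minimal complex $\mathcal P_p$ of finite free $R$-modules. Then $\mathcal P_p^q$ has rank $\dim H^q(\wedge^p\mathbb L_X)$.

The Hodge-completed derived de Rham cohomology of $X_R/R$ is its algebraic de Rham cohomology in the sense of Hartshorne [Bh]. The latter is insensitive to nilpotents, so it equals $H^*(X,\mathbb C)\otimes R$. Writing $\ell$ for length, Theorem D(2) gives, for $m<n$,
$$\ell(R)b_m(X)\le\sum_{p+q=m}\ell(H^q\mathcal P_p)\le\sum_{p+q=m}\ell(\mathcal P^q_p)=\ell(R)b_m(X).$$
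Hence the differential $\mathcal P_p^{n-p-1}\to\mathcal P_p^{n-p}$ vanishes.

By duality, $\mathcal P_p^\vee[-n]$ represents $\mathbf R\!\operatorname{Hom}(\wedge^p\mathbb L_{X_R/R},\omega_{X_R/R})$, and its differential leaving degree $p$ is zero. So $\operatorname{Ext}^p(\wedge^p\mathbb L_{X_R/R},\omega_{X_R/R})$ surjects onto the corresponding group for every quotient of $R$.

For $p=0$, a trivialization of $\omega_X$ lifts, so $\omega_{X_R/R}$ is trivial. The statement for $p=1$ is then the $T^1$-lifting property of Ran and Kawamata, which implies unobstructedness [FMa]. ∎

The same argument shows that, in any algebraic family with a fibre of type (CY), the relative dualizing sheaf is trivial near that fibre. Indeed, the relevant differential vanishes modulo every power of the maximal ideal of the base.

## 6. Lifting sections from the most singular locus

Let $Y=\mathbb P(E)$, and let $q:U\to Y$ be the natural $\mathbb G_m$-bundle. Let $b:\widetilde W\to W$ be the blow-up of the zero section. Then $\widetilde W$ is a line bundle over $Y$, and $\kappa:U\hookrightarrow\widetilde W$ is the complement of its zero section. The Euler vector field $\theta$ equals $y\partial_y$ in a fibre coordinate $y$ on $\widetilde W$.

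Assume $X$ is singular, and write $\gamma_0=p+\alpha$ with $p$ an integer and $0\le\alpha<1$. The homogeneous ideal $\mathcal I^{>\gamma_0}$ defines a nonempty subscheme $Z=Z(X)\subset Y$, supported where the minimal exponent is smallest. Compare the centres of minimal exponent in [SY].

Put $M=\Phi_\alpha|_U$. On $U$ we have
$$\mathcal K^{\gamma_0}=\mathcal K,\qquad F_{p-1}M=0,\qquad \mathcal G^{\gamma_0}=F_pM\otimes A=\mathcal O_{q^{-1}Z}.$$
By Lemma 2.1, $Z$ is reduced, and so it is a subscheme of $\mathbb P(T^1_X)$. We grade $q_*F_pM=\bigoplus_kA^{-1}\otimes\mathcal O_Z(k)$ by $k$. These definitions and the next lemma do not require $X$ to be projective.

**Lemma 6.1.**

1. *A local section of $q_*F_pM$ of degree $k$ is killed by a power of $\theta+k-e(X)$.*
2. *Let $M'$ be a Hodge module on $U$ with $F_{p-1}M'=0$. Suppose a local section of $q_*F_pM'$ is killed by a power of $\theta+\mu$. Then it extends to $F_p\kappa_*M'$ if $\mu\ge0$, and to $F_p\kappa_!M'$ if $\mu>0$.*

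*Proof.* (1) The section has the form $\eta\otimes[h\partial_t^p\delta]$, where $h$ has degree $k$ and $\eta$ is a volume form with $\operatorname{Lie}_\theta\eta=r\eta$. Since $\theta(w)=w$, formula (4) gives
$$\theta(h\partial_t^p\delta)=(k-p-\partial_tt)\,h\partial_t^p\delta.$$
So the left action of $\theta$ has generalized eigenvalue $k-\gamma_0$. The right action therefore has generalized eigenvalue $-(r+k-\gamma_0)=e(X)-k$.

(2) The operator $\theta+\mu$ is invertible on $\operatorname{gr}_V^\beta\kappa_*M'$ for $\beta<\mu$. So the section lies in $V^\mu$, and (H4) applies. ∎

**Proposition 6.2.** *Suppose (F) holds and $e(X)\le1$, or (CY) holds and $e(X)<1$. Then the composite*
$$\operatorname{Ext}^1(\mathbb L_X,\mathcal O_X)\to H^0(X,T^1_X)\to H^0(Z,\mathcal O_Z(1))$$
*is surjective.*

*Proof.* Regard $\sigma\in H^0(\mathcal O_Z(1))$ as an element of $H^0(U,\mathcal G^{\gamma_0})$. We claim that it extends to $H^0(W,\mathcal G^{\gamma_0})$.

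If $e(X)<1$, Lemma 6.1 extends $\sigma$ to a section of $F_p\kappa_!M\otimes A$. Apply $G_p(-)\otimes A$ to the adjunction morphism $b_*\kappa_!M\to\Phi_\alpha$. By (H1), the image of this section is the desired extension.

If $e(X)=1$, we are in case (F), and $\sigma$ extends to $F_p\kappa_*M\otimes A$. The triangle
$$i_*i^!\Phi_\alpha\to\Phi_\alpha\to b_*\kappa_*M\xrightarrow{+1}$$
places the obstruction to the claim in $H^1(X,G_p(i^!\Phi_\alpha)\otimes A)$. By (6), $i^!\Phi_\alpha$ lies in perverse degrees $\le0$. So this group vanishes by (H2).

Corollary 5.2 lifts the extension to $H^0(W,\mathcal K^{\gamma_0})$. Its image in $H^0(W,\mathcal K)$ induces a function on $C$ that restricts to $\sigma$ on $q^{-1}Z$. The weight-one component under (3) is the required first-order deformation. ∎

## 7. Sections on nearby fibres

**Proposition 7.1.** *Let $\mathcal X\to S$ be a flat projective lci family over a smooth connected affine curve, with a chart as in Proposition 3.1. Suppose that a fibre $X_0$ satisfies (F) or (CY), and that $T^1_{X_0}$ is globally generated. If $e(X_s)\le1$ for general $s$, then*
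$$H^0(Z(X_s),\mathcal O(1))\ne0$$
*for general $s$. Here $X_s$ carries the induced chart.*

*Proof.* We shrink $S$ around $0$ as needed. Let $u$ be a function with divisor $0$, and put $S^*=S\setminus\{0\}$. The letter $\iota$ denotes the inclusion of $\{u\neq0\}$ in any of our spaces.

Form $W,U,Y,\widetilde W$ from the chart of $\mathcal X$. Define $\gamma_0,p,Z,M$ as in Section 6, using only the part over $S^*$. The loci in $Y$ where the exponent is bounded above are proper over $S$. By (E4), we may therefore assume that $Z$ is flat and surjective over $S^*$, and that
$$(Z_s)_{\rm red}=Z(X_s),\qquad \gamma_0-r=e(X_s)\le1\qquad(s\neq0).$$
As $Z$ is reduced and flat over $S^*$, it suffices to find a nonzero section of $\mathcal O_Z(1)$.

*Step 1: extension over $0$.* Set
$$\overline M=\iota_!M,\qquad\widetilde M=\kappa_*\overline M,\qquad\widetilde F=F_p\widetilde M.$$
The $V$-filtrations along $u=0$ and along the zero section of $\widetilde W$ are stable under $\theta$. By Lemma 6.1(1), the homogeneous components of a section are obtained by applying polynomials in $\theta$. So (H4) shows that $F_p\overline M$ and $\widetilde F$ are graded.

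In particular,
$$q_*F_p\overline M\otimes A=\bigoplus_k\mathcal F(k)$$
for a coherent extension $\mathcal F\subset\iota_*\mathcal O_Z$ of $\mathcal O_Z$. This is an $S$-flat sheaf on the projective $S$-scheme $\mathbb P(T^1_{\mathcal X/S})$. By Lemma 6.1(2), the degree-one summand of $\widetilde F\otimes A$ is all of $\mathcal F(1)$.

Put $\mathcal F_0=\mathcal F/u\mathcal F$. Since $H^0(\mathcal O_{Z_s})\neq0$ for $s\neq0$, semicontinuity gives $H^0(\mathcal F_0)\ne0$. Now $\mathcal F_0$ is a sheaf on $\mathbb P(T^1_{X_0})$, where $\mathcal O(1)$ is globally generated. Hence $H^0(\mathcal F_0(1))\ne0$. It remains to prove that
$$H^0(\mathcal F(1))\to H^0(\mathcal F_0(1))\quad\text{is surjective.}\tag{11}$$

*Step 2: direct images have no $u$-torsion.* Because $w$ is homogeneous, the constructible complex underlying $\overline M$ is monodromic, that is, its cohomology sheaves are locally constant along the fibres of $q$. For such a complex, the stalk of $\kappa_*\overline M$ at a point $\xi$ of the zero section is $\mathbf R\Gamma(q^{-1}(\xi),\overline M)$. Thus all stalks of $\widetilde M$ over $u=0$ vanish.

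Let $g$ be a projective $S$-morphism from the support of $\widetilde M$ to a smooth $S$-variety. Proper base change and exactness of $\iota_!$ give
$$\mathcal H^jg_*\widetilde M=\iota_!\iota^*\mathcal H^jg_*\widetilde M.$$
By (H1) and (H4), it follows that $R^jg_*\widetilde F=F_pV^{>0}\mathcal H^jg_*\widetilde M$, where $V$ is taken along $u=0$. Then (H3) gives two consequences.

* The sheaf $R^jg_*\widetilde F$ has no $u$-torsion.
* Its quotient by $u$ has a finite filtration with graded pieces $F_pN=G_p(N)$. Here $N$ runs through the Hodge modules $\operatorname{gr}_V^\beta\mathcal H^jg_*\widetilde M$ with $0<\beta\le1$.

*Step 3: case (CY).* We may assume that $A|_{\mathcal X}$ is trivial and $T^1_{\mathcal X/S}$ is relatively ample. Take $g=f\circ b$, where $f$ is the relative version of (8), with affine target $\mathbb A^a\times S$. By Step 2, $H^1(\widetilde F)$ has no $u$-torsion. Neither does its summand $H^1(\mathcal F(1))$, and (11) follows.

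*Step 4: case (F).* Take $g=b$. Let $\rho:Y\to P$ be the projection, and put $\mathcal R=\rho_*\mathcal F(1)$. Twist the conclusions of Step 2 by $A$ and take degree-one summands.

First, $R^1\rho_*\mathcal F(1)$ has no $u$-torsion, so $\mathcal R/u\mathcal R=\rho_*\mathcal F_0(1)$. Second, the modules $N$ are supported on $\operatorname{Spec}\operatorname{Sym}T^1_{X_0}$, and $A|_{X_0}$ is ample. Lemma 5.1(1) thus gives $H^1(\mathcal R/u\mathcal R)=0$.

So $u$ acts surjectively on the finite $\mathcal O(S)$-module $H^1(\mathcal R)$, and hence bijectively. This proves (11). ∎

## 8. Proofs of the smoothing theorems

A point $\xi\in\mathbb P(T^1_X)$ over $x\in X$ is a nonzero linear form on $T^1_X\otimes\mathbb C(x)$, up to scale. It defines a linear form $\operatorname{ev}_\xi$ on $\operatorname{Ext}^1(\mathbb L_X,\mathcal O_X)$. The next lemma is a variant of the generic smoothness argument in [FM].

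**Lemma 8.1.** *In a flat lci family over a smooth variety $\mathcal H$, for general $h\in\mathcal H$, every $\operatorname{ev}_\xi$ with $\xi\in\mathbb P(T^1_{X_h})$ vanishes on the Kodaira–Spencer image of $T_h\mathcal H$.*

*Proof.* Cover the family by finitely many open sets, each defined by a regular sequence $f_i(x,h)$. Put $w'=\sum y_if_i$, and let $\Sigma$ be the locus where the derivatives of $w'$ in $x$ and $y$ vanish. Its points are the linear forms on the fibres of $T^1$. Such a form takes the value $\pm v(w')$ on the Kodaira–Spencer class of $v\in T_h\mathcal H$.

Stratify $\Sigma$ by smooth varieties, and shrink $\mathcal H$ so that all strata are smooth over it. At a point of a stratum, $dw'$ kills the tangent space of the stratum, since $w'|_\Sigma=0$. It also kills the $x$- and $y$-directions. These subspaces span the whole tangent space, so $v(w')=0$. ∎

For $L$ ample, let $c:\operatorname{Ext}^1(\mathbb L_X,\mathcal O_X)\to H^2(\mathcal O_X)$ be the product with $c_1(L)$. Its kernel consists of the first-order deformations to which $L$ extends.

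**Lemma 8.2.** *Assume (F), or assume (CY) and $(*)$. Then $c$ is surjective. If $\operatorname{ev}_\xi$ vanishes on $\ker c$, then $\operatorname{ev}_\xi=0$.*

*Proof.* This is trivial if $H^2(\mathcal O_X)=0$, which includes case (F). Otherwise $n\geq2$, and the transpose of $c$ is, up to sign,
$$H^{n-2}(\mathcal O_X)\to H^{n-1}(\mathbb L_X),\qquad\beta\mapsto c_1(L)\beta.$$
We claim that if $\beta\ne0$, then $c_1(L)\beta$ is nonzero on $X\setminus\{x\}$ for every point $x$.

If the singularities are isolated, take a smooth hypersurface section $D$ of high degree avoiding $x$. Then $H^{n-2}(\mathcal O_X(-D))=0$, so $\beta|_D\ne0$. Hard Lefschetz on $D$ proves the claim.

If $n=2$, Theorem D(2) shows that $\beta$ is a locally constant function. Pull back to the normalization of a complete curve that avoids $x$ and on which $\beta\ne0$. The claim follows because $L$ has positive degree there.

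The claim shows that $c$ is surjective. The form $\operatorname{ev}_\xi$ is induced by a morphism $\mathbb L_X^\vee\to\mathbb C(x)[-1]$. By duality, its class in $H^{n-1}(\mathbb L_X)$ vanishes on $X\setminus\{x\}$. If $\operatorname{ev}_\xi$ kills $\ker c$, this class has the form $c_1(L)\beta$, and the claim forces $\beta=0$. ∎

**Proof of Theorems A(2) and B(2).** We know that $X$ is unobstructed. Changing a lift of $X$ over a small extension by a class $v$ changes the obstruction to lifting $L$ by $c(v)$. Since $c$ is surjective, $(X,L)$ is unobstructed.

Embed $X$ by a high power of $L$. As in [FM, §4], the local Hilbert functor is smooth over the deformation functor of $(X,L)$. Let $\mathcal H$ be a small smooth irreducible neighbourhood of $[X]$ in the Hilbert scheme. At every $h\in\mathcal H$ we have $H^1(\mathcal O_{X_h}(1))=0$, so the Kodaira–Spencer image is the kernel of the map $c$ for $(X_h,\mathcal O(1))$.

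The sheaf $T^1$ commutes with base change. In Theorem B we may therefore assume that all fibres satisfy (CY) and $(*)$. In Theorem A we may assume that all fibres are Fano.

By (E4), $e(X_h)$ is constant on a dense open subset of $\mathcal H$, which we shrink so that Lemma 8.1 holds on it. Suppose the constant is $\le1$ in Theorem A, or $<1$ in Theorem B.

Choose a smooth connected affine curve $S\to\mathcal H$ passing through $[X]$ and meeting this open subset. Choose a chart for the induced family, and let $s\in S$ be very general. Nefness passes from one fibre to a very general fibre, so $X_s$ satisfies (F) or (CY).

Proposition 7.1 gives a nonzero section of $\mathcal O(1)$ on $Z(X_s)$. Since $Z(X_s)$ is reduced, the section is nonzero at some point $\xi$. Proposition 6.2 then shows that $\operatorname{ev}_\xi\ne0$. By Lemma 8.2, $\operatorname{ev}_\xi$ is nonzero on the Kodaira–Spencer image of the tangent space of $\mathcal H$. This contradicts Lemma 8.1.

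Thus the general deformation has $e>1$ in Theorem A, and $e\ge1$ in Theorem B. Now apply (E1) and (E2). ∎

**Proof of Theorem C.** Put $\mathcal Q=\mathcal K/\mathcal K^{r+1}$. By (E1) and (E3), $\mathcal I^r=\mathcal O_W$ over the Du Bois locus of $X$. So the terms of $\mathcal Q$ in negative degrees are supported over a subset of $X$ of dimension at most one.

Since $\pi$ is affine, $H^{j+1}(W,\mathcal H^{-j}\mathcal Q)=0$ for $j\ge1$. Together with Corollary 5.2, this shows that
$$H^0(W,\mathcal K)\to H^0(W,\mathcal H^0\mathcal Q)=H^0(C,\mathcal O_C/\mathcal I^{r+1}\mathcal O_C)$$
is surjective.

The singularities are hypersurface singularities, so $C\cap U$ has a single $\mathbb G_m$-orbit over each singular point. No singular point is 1-Du Bois, so $\mathcal I^{r+1}$ vanishes at every point of $C\cap U$. Hence every section of $T^1_X$ agrees, at all points of $\mathbb P(T^1_X)$, with the image of a global first-order deformation.

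Global generation now gives $\operatorname{ev}_\xi\ne0$ for every $\xi$. By Lemma 8.2, the map $T_{[X]}\mathcal H\otimes\mathcal O_X\to T^1_X$ is surjective. The general fibre over $\mathcal H$ is then smooth by [FM, Theorem 1.2]. ∎

## 9. A non-smoothable nodal Fano fivefold

Let $D$ be a smooth del Pezzo threefold of degree one. Thus $-K_D=2H$ with $H$ ample, $H^3=1$ and $h^0(H)=3$. A basis of $H^0(H)$ cuts out a single reduced point $o$.

Let $X$ be a general member of $|H\boxtimes H|$ on $P=D\times D$. In suitable bases its equation is
$$x_1y_1+x_2y_2+x_3y_3=0.$$
By Bertini's theorem, $X$ is smooth off $(\{o\}\times D)\cup(D\times\{o\})$. Along this locus, the equation shows that the only singularity is an ordinary double point at $(o,o)$. Moreover, $\omega_X^{-1}=(H\boxtimes H)|_X$ is ample.

All cohomology of $\mathcal O_D(-H)$ vanishes. By the Künneth formula, so does all cohomology of $T_P(-X)$. Hence $H^1(T_P|_X)=H^1(T_D)^{\oplus2}$. Also $H^0(\mathcal O_P(X))\to H^0(N_{X/P})$ is surjective, since $H^1(\mathcal O_P)=0$.

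Deform the two factors in their Kuranishi families, which are smooth, and vary the divisor. The exact sequence
$$H^0(N_{X/P})\to\operatorname{Ext}^1(\mathbb L_X,\mathcal O_X)\to H^1(T_P|_X)$$
shows that this family has surjective Kodaira–Spencer map. So every small deformation of $X$ is a member of $|H_1\boxtimes H_2|$ on a product of two del Pezzo threefolds of degree one. Every such member is singular at the product of the two base points.

Thus $X$ is not smoothable, although $T^1_X$ is ample and globally generated.
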